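\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fr}{\mathsf{e}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\from}{\colon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dimA}{\dim_{\mathrm{A}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}

\title[Subsets of $\HH_1$ that embed in $L_1$]{The subsets of the Heisenberg group that embed in $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subset of the first Heisenberg group admits a bi-Lipschitz embedding into $L_1$ if and only if it is porous, or equivalently, has Assouad dimension less than $4$. Porosity characterizes embeddability in the same way in every nonabelian Carnot group of rank two. In the higher Heisenberg groups the critical dimension drops to $2$: every subset of a Carnot group with Assouad dimension less than $2$ embeds in $L_1$, while $\HH_2$ contains a set of Assouad dimension $2$ that does not. The embeddings come from random functions whose horizontal gradients are kept in a fixed cone through arbitrarily many perturbations.
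\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Assouad \cite{As}, a doubling metric space embeds in a Euclidean space once its metric has been raised to a power less than one. Many applications, such as those to cut problems in graphs, need an embedding of the metric itself, and for these the natural target is $L_1=L_1([0,1])$. We say that a metric space $(X,d)$ \emph{embeds in $L_1$ with distortion $D$} if there is a map $f\from X\to L_1$ such that
$$D^{-1}d(p,q)\le \|f(p)-f(q)\|_1\le d(p,q)\qquad\text{for all }p,q\in X.$$
All embeddings in this paper are bi-Lipschitz.

The Heisenberg groups $\HH_n$, and more generally the nonabelian Carnot groups, are the basic examples of doubling spaces that are hard to embed. Semmes \cite{Se} deduced from Pansu's differentiation theorem \cite{Pa} that they do not embed in Euclidean spaces. Lipschitz maps to $L_1$ need not be differentiable anywhere, so this argument says nothing about $L_1$. Lee and Naor \cite{LN2} conjectured that $\HH_1$ does not embed in $L_1$ either, and showed that this would give a counterexample to the Goemans--Linial conjecture. Their conjecture was proved by Cheeger and Kleiner, and the result was extended to all Carnot groups by Eriksson-Bique, Gartland, Le Donne, Naples, and Nicolussi Golo.

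\begin{thm}[\cite{CK1,EGLNN}]\label{thm:CK}
No nonabelian Carnot group embeds in $L_1$.
\end{thm}

Quantitative forms of this theorem for the Heisenberg groups were obtained in \cite{CKN}, and sharp ones in \cite{NY1,NY2}. These results concern the whole group, or fine nets in its balls. It is natural to ask which \emph{subsets} of the group embed.

Theorem~\ref{thm:CK} gives a necessary condition. A subset $E$ of a Carnot group is \emph{porous} if there is a $c>0$ such that every ball of radius $r$ contains a ball of radius $cr$ that misses $E$. A set that is not porous contains nearly similar copies of all finite subsets of the group, so it is no easier to embed than the group itself. Chousionis, Li, Vellis, and Zimmerman raised the question of subsets for Euclidean targets and found that, for these targets, porosity is not enough.

\begin{thm}[\cite{CLVZ}]\label{thm:CLVZ}
Every $C^{1,1}$ surface in $\HH_1$ without characteristic points locally embeds in $\R^4$. However, there is a compact porous subset of $\HH_1$ that embeds in no Euclidean space.
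\end{thm}

For $L_1$, there are two further sources of embeddable sets. Cheeger and Kleiner \cite{CK2} embedded the spaces that admit a Lipschitz light map to $\R$; such spaces have topological dimension at most one. The nonlinear Dvoretzky theorem of Mendel and Naor \cite{MN} produces embeddable subsets of $\HH_1$ of Hausdorff dimension close to $4$, but these are totally disconnected. To our knowledge, it was not known whether there is any obstruction in $\HH_1$ beyond Theorem~\ref{thm:CK}. We show that there is none.

Recall that the \emph{rank} of a Carnot group is the dimension of its horizontal layer. Besides $\HH_1$, which has homogeneous dimension $4$, the groups of rank two include the Engel group and the free nilpotent groups on two generators. We write $\dimA$ for Assouad dimension.

\begin{thm}\label{thm:main}
Let $G$ be a nonabelian Carnot group of rank two and homogeneous dimension $Q$, and let $E\subset G$. The following are equivalent:
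\begin{enumerate}
\item $E$ embeds in $L_1$;
\item $E$ is porous;
\item $\dimA E<Q$.
\end{enumerate}
When they hold, the distortion can be bounded in terms of $G$ and the porosity constant of $E$.
\end{thm}

In particular, every Ahlfors regular subset of $\HH_1$ of dimension less than $4$ embeds in $L_1$. This covers all intrinsic Lipschitz graphs of codimension one, which are Ahlfors $3$--regular \cite{FS}. The porous set in Theorem~\ref{thm:CLVZ} embeds in $L_1$ as well.

Porosity is not sufficient in higher rank, since $\HH_1$ is a porous subset of $\HH_2$. The next two theorems determine the critical dimension for $\HH_n$ when $n\ge 2$.

\begin{thm}\label{thm:two}
Let $G$ be any Carnot group. Every $E\subset G$ with $\dimA E<2$ embeds in $L_1$.
\end{thm}

\begin{thm}\label{thm:example}
There is a compact set $E\subset \HH_2$ with $\dimA E=2$ that does not embed in $L_1$.
\end{thm}

We prove Theorems~\ref{thm:main} and~\ref{thm:two} by regarding a random function $F\from G\to\R$ as a map to $L_1$. Suppose that $\E F$ is a horizontal coordinate $x$ and that $\nabla F$ always lies in a narrow cone around $\nabla x$. Then $\E|\nabla F|$ is bounded, even though $|\nabla F|$ may be very large, so the map is Lipschitz. Monotonicity plays a similar role in the embeddings of series-parallel graphs in \cite{GNRS} and of inverse limits of graphs in \cite{CK2}. To separate points, we add bumps with random signs at every scale. Naor and Young \cite{NY2} embedded balls in the discrete Heisenberg group by adding layers of bumps to a vertical plane; there, the number of layers of a given size is limited because each layer tilts the surface further.

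The main problem is thus to undo the tilt. We push it off $E$ and into the nearby holes, using functions related to the width functions of Alberti, Cs\"ornyei, and Preiss \cite{ACP}; see \cite{DES} for a quantitative theory of the associated tangent fields. This works except where $E$ nearly contains a long horizontal curve on which $x$ is almost constant. Near some points, $E$ may contain such curves for every choice of $x$. We therefore run the construction for several coordinates at once, sort the exceptional points into boundedly many levels, and show by a counting argument that some coordinate is always available.

Two questions remain. Our bound on the distortion is poor; what is its true dependence on the porosity constant? And does every metric space of Assouad dimension less than $2$ embed in $L_1$?

\subsection{Outline of paper}
Section~\ref{sec:prelim} fixes notation and states the standard facts that we use. In Section~\ref{sec:initial}, we define thin sets and reduce Theorems~\ref{thm:main} and~\ref{thm:two} to the statement that thin sets embed in $L_1$. In Section~\ref{sec:correctors}, we construct the functions that undo the tilt, and in Section~\ref{sec:proof} we use them to embed thin sets. Section~\ref{sec:example} contains the proof of Theorem~\ref{thm:example}.

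\section{Preliminaries}\label{sec:prelim}

\subsection{Carnot groups}
We refer to \cite{LD} for background. Let $G$ be a Carnot group with identity $\zero$ and dilations $\delta_t$. Let $V$ be its horizontal layer, equipped with an inner product, and let $m=\dim V$. We assume that $m\ge 2$, since otherwise $G=\R$. Let $d$ be the Carnot--Carath\'eodory metric, which is left-invariant and geodesic, and let $\pi\from G\to V$ be the abelianization, which is $1$--Lipschitz. We write $B(p,r)$ for an open ball and $\cN_r(S)$ for the open $r$--neighborhood of $S$. Haar measure $|\cdot|$ is bi-invariant, and we normalize it so that $|B(p,r)|=r^Q$.

The \emph{velocity} of a Lipschitz curve $\gamma$ in $G$ is $\dot\gamma=(\pi\circ\gamma)'\in V$. For a smooth function $F$ and $v\in V$, let
$$\partial_vF(p)=\frac{\mathrm{d}}{\mathrm{d}t}F(p\exp(tv))\Big|_{t=0}.$$
The horizontal gradient $\nabla F\from G\to V$ is defined by $\langle\nabla F,v\rangle=\partial_vF$, so that $(F\circ\gamma)'=\langle\nabla F(\gamma),\dot\gamma\rangle$ almost everywhere. We set $|\nabla^2F|=\max_{|v|=1}|\partial_v\nabla F|$.

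\subsection{Porosity and Assouad dimension}
A set $E\subset G$ is \emph{$(C,\beta)$--homogeneous} if, for all $p\in G$ and $0<r\le R$, the set $E\cap B(p,R)$ can be covered by at most $C(R/r)^\beta$ balls of radius $r$. This property is preserved by left translations and dilations, and it implies that
\begin{equation}\label{eq:nbhd}
|\cN_r(E)\cap B(p,R)|\le 4^Q C R^\beta r^{Q-\beta}\qquad\text{when }0<r\le R\text{ and }\beta\le Q.
\end{equation}
The \emph{Assouad dimension} of $E$ is the infimum of the $\beta$ such that $E$ is $(C,\beta)$--homogeneous for some $C$. The following lemma is standard in Ahlfors regular spaces; see \cite{BHR,JJ}.

\begin{lemma}\label{lem:porous}
A set $E\subset G$ is porous if and only if $\dimA E<Q$. A porous set is $(C,\beta)$--homogeneous for some $C$ and some $\beta<Q$ that depend only on $G$ and the porosity constant.
\end{lemma}

\subsection{Maps to $L_1$}
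Ultraproducts of $L_1$ spaces are $L_1$ spaces, and their separable subspaces embed isometrically in $L_1$. This has the following well-known consequence; see, e.g., \cite{Os}.

\begin{lemma}\label{lem:finite}
If every finite subset of a separable metric space $X$ embeds in $L_1$ with distortion $D$, then so does $X$.
\end{lemma}

In Section~\ref{sec:example}, we will also use the extension theorem of Lee and Naor.

\begin{thm}[\cite{LN1}]\label{thm:extension}
Let $X$ be a doubling metric space. Every $1$--Lipschitz map from a subset of $X$ to a Banach space extends to a $C$--Lipschitz map on $X$, where $C$ depends only on the doubling constant.
\end{thm}

\section{Initial reductions}\label{sec:initial}

In this section, we isolate the property of $E$ that our construction needs. A \emph{frame} is an ordered orthonormal basis $\fr=(e_0,\dots,e_{m-1})$ of $V$. When a frame is understood, we write $v_i=\langle v,e_i\rangle$ and $\partial_i=\partial_{e_i}$. Given an integer $L\ge 1$ and $1\le i\le m-1$, let
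$$P_i=\{v\in V : v_i=1,\ |v_0|\le L^{-1},\text{ and }|v_{i'}|\le 2\text{ for }i'\ne 0,i\}.$$
A \emph{$P_i$--curve} is a Lipschitz curve whose velocity lies in $P_i$ almost everywhere. Such a curve has speed at most $2\sqrt m$, and it nearly follows a level set of $\langle\pi,e_0\rangle$. We say that a set $S\subset G$ \emph{obstructs $\fr$ at $p$} if, for some $i$, there is a $P_i$--curve $\gamma\from[0,L]\to\cN_2(S)$ with $\gamma(0)\in B(p,2)$.

\begin{defn}\label{def:thin}
Fix $L$, frames $\fr^1,\dots,\fr^K$, and integers $k_0,\dots,k_{N-1}\ge 0$ with
$$k_0+\dots+k_{N-1}<K.$$
For $E\subset G$, let $S_0(E)=\cN_1(E)$, and for $0\le l<N$, let
$$S_{l+1}(E)=\{p\in S_l(E) : S_l(E)\text{ obstructs more than $k_l$ of the $K$ frames at }p\}.$$
We say that $E$ is \emph{thin} with respect to these data if $S_N(\delta_tE)=\emptyset$ for every $t>0$.
\end{defn}

The sets $S_l(E)$ increase with $E$, so a subset of a thin set is thin with respect to the same data. Both embedding theorems will follow from the next proposition.

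\begin{prop}\label{prop:thin}
Every thin subset of a Carnot group $G$ embeds in $L_1$, with distortion depending only on $G$, $K$, $L$, and $N$.
\end{prop}

To apply it, we need two criteria for thinness.

\begin{lemma}\label{lem:rank-two}
Let $G$ have rank two, and let $E\subset G$ be $(C,\beta)$--homogeneous with $\beta<Q$. Then $E$ is thin with respect to data that depend only on $G$, $C$, and $\beta$.
\end{lemma}

\begin{proof}
Let $N$ be twice the topological dimension of $G$, let $K=N+1$, and let $k_l=1$ for all $l$. Choose the frames so that the vectors $u_j=e^j_1$ are pairwise linearly independent. Call $\mathbf j=(j_1,\dots,j_N)\in\{1,\dots,K\}^N$ a \emph{word} if consecutive entries are distinct, and define $\Phi_{\mathbf j}\from\R^N\to G$ by
$$\Phi_{\mathbf j}(t)=\exp(t_1u_{j_1})\cdots\exp(t_Nu_{j_N}).$$
In exponential coordinates, this is a polynomial map.

We first show that $\Phi_{\mathbf j}$ is a submersion almost everywhere. Let $Y_l$ be the Zariski closure of the set of products of the first $l$ factors. The $Y_l$ form an increasing sequence of irreducible algebraic sets, and $Y_l\exp(tu_{j_{l+1}})\subset Y_{l+1}$ for all $t$. If $\dim Y_l=\dim Y_{l+2}$, then $Y_l=Y_{l+1}=Y_{l+2}$. In that case, $Y_l$ is invariant under right multiplication by two one-parameter subgroups that generate $G$, so $Y_l=G$. By our choice of $N$, it follows that $Y_N=G$. The components of $\Phi_{\mathbf j}$ are therefore algebraically independent, so its differential is surjective off a proper algebraic subset.

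Consequently, the push-forward under $\Phi_{\mathbf j}$ of Lebesgue measure on $[0,1]^N$ is absolutely continuous. There are finitely many words, so there is a $c=c(G)>0$ such that for every word $\mathbf j$ and every Borel set $U\subset G$,
\begin{equation}\label{eq:ac}
|\Phi_{\mathbf j}^{-1}(U)\cap[0,1]^N|\ge K^{-N}\quad\Longrightarrow\quad|U|\ge c.
\end{equation}

Since dilates of $E$ are $(C,\beta)$--homogeneous, it is enough to show that $S_N=S_N(E)$ is empty when $L$ is large in terms of $G$, $C$, and $\beta$. Suppose not. After a translation, we may assume that $\zero\in S_N$. For each $t\in\{0,\dots,L-1\}^N$, we construct a word $\mathbf j(t)$ and points $p_l\in S_{N-l}$, starting with $p_0=\zero$. Given $p_{l-1}$, the set $S_{N-l}$ obstructs at least two frames at $p_{l-1}$. Let $\fr^{j_l}$ be one of them, with $j_l\ne j_{l-1}$ if $l>1$, and let $\gamma_l$ be a corresponding curve. Choose $p_l\in S_{N-l}$ with $d(p_l,\gamma_l(t_l))<2$. Then
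$$p_{l-1}^{-1}p_l\in B(\zero,2)\cdot\gamma_l(0)^{-1}\gamma_l(t_l)\cdot B(\zero,2).$$

We have $|\dot\gamma_l-u_{j_l}|\le L^{-1}$. By Gr\"onwall's inequality and the uniform continuity of multiplication on compact sets,
$$d\big(\delta_{1/L}(p_N),\Phi_{\mathbf j(t)}(t')\big)\le\omega(L)\qquad\text{for all }t'\in L^{-1}\big(t+[0,1]^N\big),$$
where $\omega$ depends only on $G$ and $\omega(L)\to0$ as $L\to\infty$. Some word $\mathbf j$ equals $\mathbf j(t)$ for at least $K^{-N}L^N$ values of $t$. Since $p_N\in\cN_1(E)$, the map $\Phi_{\mathbf j}$ sends the corresponding cubes into
$$U=\cN_{\omega(L)+1/L}(\delta_{1/L}E)\cap B(\zero,N+1).$$
Thus $|U|\ge c$ by \eqref{eq:ac}. When $L$ is large, this contradicts \eqref{eq:nbhd}.
\end{proof}

\begin{lemma}\label{lem:dim-two}
Let $G$ be any Carnot group, and let $E\subset G$ be $(C,\beta)$--homogeneous with $\beta<2$. Then $E$ is thin with respect to data that depend only on $G$, $C$, and $\beta$.
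\end{lemma}

\begin{proof}
Let $u_1,\dots,u_m$ be an orthonormal basis of $V$ and let $x_j=\langle\pi,u_j\rangle$. Let $K=m$, and let $\fr^j$ be a reordering of this basis with $e^j_0=u_j$. Take $N=2$, $k_0=m-1$, and $k_1=0$. As before, it is enough to show that $S_2(E)$ is empty for large $L$.

If it is not, then there is a curve $\gamma\from[0,L]\to\cN_2(S_1)$, of speed at most $2\sqrt m$, along which some $x_j$ increases at unit rate. The set $S_0$ obstructs every frame at every point of $S_1$; in particular, it obstructs $\fr^j$. Hence for each $t\in[0,L]$, there is a curve $\gamma_t\from[0,L]\to\cN_3(E)$, of speed at most $2\sqrt m$, that starts in $B(\gamma(t),4)$ and satisfies
$$|x_j(\gamma_t(t'))-x_j(\gamma(t))|\le5\quad\text{and}\quad d(\gamma_t(t'),\gamma_t(t''))\ge|t'-t''|$$
for all $t',t''\in[0,L]$. The points $\gamma_t(t')$ with $t,t'\in20\Z\cap[0,L]$ are therefore $10$--separated. Moving each of them by less than $3$, we obtain a $4$--separated set of at least $(L/20)^2$ points of $E$ in a ball of radius $4\sqrt mL+7$. Since $\beta<2$, this is impossible for large $L$.
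\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:two}, assuming Proposition~\ref{prop:thin}]
Theorem~\ref{thm:two} follows from Lemma~\ref{lem:dim-two} and the proposition. In Theorem~\ref{thm:main}, conditions (2) and (3) are equivalent by Lemma~\ref{lem:porous}. They imply (1), with the stated bound, by Lemma~\ref{lem:rank-two} and the proposition.

Suppose that $E$ embeds with distortion $D$ and is not porous. For every $0<c<\frac12$, there is a ball $B(p,r)$ such that every point of $B(p,r/2)$ is within $cr$ of $E$. Given a finite set $X\subset G$, we translate and dilate it to a subset of $B(p,r/2)$ of diameter $r/4$, and then move each point to a nearby point of $E$. For small $c$, this embeds $X$ in $E$ with distortion at most $2$. By Lemma~\ref{lem:finite}, $G$ embeds in $L_1$ with distortion $2D$, contrary to Theorem~\ref{thm:CK}.
\end{proof}

\section{Correctors}\label{sec:correctors}

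Throughout this section, we fix $L$ and a frame $\fr$. For $1\le i\le m-1$, the dual cone of $P_i$ is
\begin{equation}\label{eq:dual}
\begin{aligned}
P_i^*&=\{g\in V:\langle g,v\rangle\ge0\text{ for all }v\in P_i\}\\
&=\Big\{g\in V: g_i\ge L^{-1}|g_0|+2\sum_{i'\ne0,i}|g_{i'}|\Big\}.
\end{aligned}
\end{equation}
A nonzero compactly supported function cannot have its gradient in $P_i^*$ everywhere. The next lemma shows that this is possible on a set that does not obstruct $\fr$. Let $R=2\sqrt mL+3$.

\begin{lemma}\label{lem:corrector}
There is an $M=M(G,L)\ge1$ with the following property. Let $S\subset G$ and $c\in S$, and suppose that $S$ does not obstruct $\fr$ at $c$. Then for each $1\le i\le m-1$, there is a smooth function $h$, supported in $B(c,R)$, such that
\begin{enumerate}
\item $|h|+|\nabla h|+|\nabla^2h|\le M$;
\item $\nabla h(q)\in P_i^*$ for all $q\in S$;
\item $\nabla h=e_i$ on $B(c,1)$.
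\end{enumerate}
\end{lemma}

We call $h$ an \emph{$i$--corrector} for $S$ at $c$.

\begin{proof}
We may assume that $c=\zero$. Let $\Omega$ be the set of endpoints $\gamma(t)$ of $P_i$--curves $\gamma\from[0,t]\to\cN_2(S)$ with $t\ge0$ and $\gamma(0)\in B(\zero,2)$. By hypothesis, each such curve has $t<L$, so
$$B(\zero,2)\subset\Omega\subset B(\zero,R-1).$$
Small left translates of such a curve are curves of the same kind, so $\Omega$ is open. Let
$$H=\big(2+\langle\pi,e_i\rangle\big)\mathbf 1_\Omega.$$
Then $0\le H\le L+4$. A $P_i$--curve in $\cN_2(S)$ that enters $\Omega$ remains in $\Omega$, so $H$ is nondecreasing along every $P_i$--curve in $\cN_2(S)$.

Choose a symmetric neighborhood $W$ of $\zero$ such that $d(yq,q)<1$ for all $y\in W$ and $q\in\overline{B}(\zero,R)$. Let $\chi\ge0$ be a smooth function with integral $1$ and compact support in $W$. Both choices depend only on $G$ and $L$. Define
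$$h(q)=\int_G H(yq)\chi(y)\ud y=\int_G H(z)\chi(zq^{-1})\ud z.$$
Then $h$ is smooth and supported in $B(\zero,R)$, and the second formula gives (1).

Let $q\in S\cap B(\zero,R)$, $v\in P_i$, and $y\in W$. For $0\le t\le(2\sqrt m)^{-1}$, the $P_i$--curve $t\mapsto yq\exp(tv)$ lies in $B(q,2)\subset\cN_2(S)$. Hence $h(q\exp(tv))$ is nondecreasing on this interval, and $\langle\nabla h(q),v\rangle\ge0$. This proves (2).

Finally, if $q\in B(\zero,1)$, then $yq\in B(\zero,2)\subset\Omega$ for all $y\in W$. Since $\pi$ is a homomorphism, $h-\langle\pi,e_i\rangle$ is constant on $B(\zero,1)$. This proves (3).
\end{proof}

Next we measure the effect of correctors on a random gradient. All of our probability spaces are finite, and all of their points have positive probability. If $w$ is a random vector in $V$ with $w_0>0$, we set
$$s_i(w)=\max\frac{|w_i|}{w_0},\qquad s(w)=\sum_{i=1}^{m-1}s_i(w),$$
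where the maximum is over the probability space. We call $s(w)$ the \emph{slope} of $w$. Note that $s_i(w)$ and $s(w)$ are not random.

\begin{lemma}\label{lem:perturb}
Let $a>0$ be a random variable and let $0\le\zeta\le\frac14$. Let $w$ and $z$ be random vectors with $w_0\ge\frac34a$, $s(w)\le1$, and $|z|\le\zeta a$. Then $w_0+z_0>0$ and $|s_i(w+z)-s_i(w)|\le4\zeta$ for each $i$. In particular, $|s(w+z)-s(w)|\le4m\zeta$.
\end{lemma}

\begin{proof}
We have $w_0+z_0\ge a/2$, so
$$\left|\frac{w_i+z_i}{w_0+z_0}-\frac{w_i}{w_0}\right|=\frac{|z_i-z_0w_i/w_0|}{w_0+z_0}\le4\zeta.\qedhere$$
\end{proof}

The bound in the next lemma has no error term. This matters because it will be applied at arbitrarily many scales.

\begin{lemma}\label{lem:decrease}
Let $w$ be a random vector with $w_0>0$ and $s(w)\le(16L)^{-1}$. For each $\alpha$ in a finite set, let $i(\alpha)\in\{1,\dots,m-1\}$, let $g^\alpha\in P^*_{i(\alpha)}$ be a nonrandom vector, and put
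$$t_\alpha=g^\alpha_{i(\alpha)}\ge0,\qquad\sigma_\alpha=s_{i(\alpha)}(w).$$
Suppose that $\sum_\alpha t_\alpha\le1$, and let $b_\alpha$ be random variables with $|b_\alpha-w_{i(\alpha)}|\le\frac1{10}\sigma_\alpha w_0$. Then $w'=w-\sum_\alpha b_\alpha g^\alpha$ satisfies
$$w'_0\ge\frac34w_0\qquad\text{and}\qquad s(w')\le s(w)-\frac14\sum_\alpha t_\alpha\sigma_\alpha.$$
\end{lemma}

\begin{proof}
Write $s=s(w)$ and $T=\sum_\alpha t_\alpha\sigma_\alpha$, so that $T\le s\le(16L)^{-1}$. Note that $|b_\alpha|\le\frac{11}{10}\sigma_\alpha w_0$. For $i\ge1$,
$$w'_i=\Big(1-\sum_{i(\alpha)=i}t_\alpha\Big)w_i-\sum_{i(\alpha)=i}t_\alpha(b_\alpha-w_i)-\sum_{i(\alpha)\ne i}b_\alpha g^\alpha_i,$$
and hence
$$\frac{|w'_i|}{w_0}\le s_i(w)-\frac9{10}\sum_{i(\alpha)=i}t_\alpha\sigma_\alpha+\frac{11}{10}\sum_{i(\alpha)\ne i}\sigma_\alpha|g^\alpha_i|.$$
The right sides are not random. By \eqref{eq:dual}, their sum over $i$ is at most
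$$s-\frac9{10}T+\frac{11}{20}T=s-\frac7{20}T.$$
Again by \eqref{eq:dual}, $|g^\alpha_0|\le Lt_\alpha$, so $w'_0\ge(1-\frac{11}{10}LT)w_0\ge\frac34w_0$. The lemma follows because
$$\Big(s-\frac T4\Big)\Big(1-\frac{11}{10}LT\Big)\ge s-\frac T4-\frac{11}{160}T\ge s-\frac7{20}T.\qedhere$$
\end{proof}

\section{Proof of Proposition~\ref{prop:thin}}\label{sec:proof}

Let $E$ be thin with respect to the data in Definition~\ref{def:thin}. By Lemma~\ref{lem:finite}, we may assume that $E$ is finite.

We begin by choosing constants. Fix a smooth function $\psi$ that equals $1$ on $B(\zero,1)$ and is supported in $B(\zero,2)$, and let $\psi_c(q)=\psi(c^{-1}q)$. Increasing the constant $M$ of Lemma~\ref{lem:corrector}, we may suppose that it works for all $K$ frames and that $|\psi|+|\nabla\psi|+|\nabla^2\psi|\le M$. Let $\nu$ bound the size of a $1$--separated subset of a ball of radius $R$. Set
$$A=16m^2\nu M,\qquad\kappa=\frac1{64mL},\qquad\eta=\frac\kappa{20A},\qquad\epsilon=\eta^{N+1},\qquad\Lambda=\frac{2R}\epsilon.$$
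Define thresholds $\tau_0>\dots>\tau_N$ by
$$\tau_0=\frac1{16L},\qquad\tau_l=\tau_{l-1}-2A\eta^{l+1}.$$
Summing the geometric series gives
\begin{equation}\label{eq:thresholds}
\tau_l-\tau_N\le4A\eta^{l+2}\qquad\text{and}\qquad\tau_N\ge\frac1{32L}\ge m\kappa+A\eta^2.
\end{equation}

We will construct smooth random functions $F^1,\dots,F^K$ on $G$. Components and slopes of $\nabla F^j$ always refer to the frame $\fr^j$. We write
$$a^j=\partial_0F^j,\qquad s^j_i(p)=s_i(\nabla F^j(p)),\qquad s^j(p)=s(\nabla F^j(p)).$$

\begin{defn}
The tuple $(F^1,\dots,F^K)$ is \emph{admissible at scale $r$} if:
\begin{enumerate}
\item[(A1)] $\E F^j=\langle\pi,e^j_0\rangle$ for each $j$;
\item[(A2)] $a^j>0$ and $s^j\le1$ on $G$ for each $j$;
\item[(A3)] $|\nabla^2F^j|\le a^j/r$ on $G$ for each $j$;
\item[(A4)] for every $p\in\cN_r(E)$ and $0\le l\le N$,
$$\#\{j:s^j(p)>\tau_l\}\le k_0+\dots+k_{l-1}.$$
\end{enumerate}
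\end{defn}

The case $l=0$ of (A4) says that every slope is at most $\tau_0$ near $E$. The case $l=N$ implies that at each point near $E$, some slope is at most $\tau_N$; this is the function to which we will add a bump. By (A1), we have $\E a^j=1$ and $\E\partial_iF^j=0$ for $i\ge1$. By (A2), we have $|\nabla F^j|\le2a^j$. Integrating along a geodesic, we get
\begin{equation}\label{eq:lipschitz}
\E|F^j(p)-F^j(q)|\le2d(p,q)\qquad\text{for all }p,q\in G.
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that $(F^j)$ is admissible at scale $\Lambda r$. Then, on an extension of the probability space, there is a tuple $(\tilde F^j)$ that is admissible at scale $r$ and satisfies
\begin{equation}\label{eq:close}
\E|\tilde F^j(p)-F^j(p)|\le\frac r4\qquad\text{for all $j$ and all }p\in G
\end{equation}
and
\begin{equation}\label{eq:separate}
\max_j\E|\tilde F^j(p)-\tilde F^j(q)|\ge\epsilon r\qquad\text{for all $p,q\in E$ with }d(p,q)\ge3r.
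\end{equation}
\end{lemma}

\begin{proof}
Replacing $E$ by $\delta_{1/r}E$ and $F^j$ by $r^{-1}F^j\circ\delta_r$, we may assume that $r=1$. Let $S_l=S_l(E)$, so that $S_N=\emptyset$. Until the last step of the proof, we fix $j$ and omit it from the notation.

\smallskip
\emph{Step 1: The construction.} For $0\le l<N$ and $1\le i\le m-1$, let
$$T_{l,i}=\{p\in S_l: S_l\text{ does not obstruct $\fr$ at }p,\ \ s(p)\le\tau_l,\ \ s_i(p)\ge\kappa\},$$
and let
$$T_N=\{p\in S_0:s(p)\le\tau_N\}.$$
Let $Z_{l,i}\subset T_{l,i}$ and $Z_N\subset T_N$ be maximal $1$--separated subsets. These sets are finite and not random. We call their elements \emph{centers} of level $l$ and level $N$, respectively. For $c\in Z_{l,i}$, let $h_{l,i,c}$ be an $i$--corrector for $S_l$ at $c$. For $c\in Z_N$, let $\xi_c$ be a uniform random sign, with all signs independent of each other and of $(F^1,\dots,F^K)$. Define
$$U_l=-\sum_{i=1}^{m-1}\sum_{c\in Z_{l,i}}\partial_iF(c)\,h_{l,i,c}\quad(0\le l<N),\qquad U_N=\sum_{c\in Z_N}\xi_c\,a(c)\,\psi_c,$$
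and
$$\tilde F=F+\sum_{l=0}^N\eta^{l+1}U_l.$$
Each $U_l$ has mean zero, so $\tilde F$ satisfies (A1). We write $\tilde a$ and $\tilde s$ for the quantities associated with $\tilde F$.

\smallskip
\emph{Step 2: Global bounds.} By (A3), $\log a$ is $\Lambda^{-1}$--Lipschitz. Integrating (A3) along a geodesic, we find that if $d(p,c)\le R$, then
\begin{equation}\label{eq:nearly-affine}
|\nabla F(c)-\nabla F(p)|\le(e^{R/\Lambda}-1)a(p)\le\epsilon a(p).
\end{equation}
By Lemma~\ref{lem:perturb}, it follows that
\begin{equation}\label{eq:slope-cont}
|s_i(c)-s_i(p)|\le4\epsilon\qquad\text{for each }i.
\end{equation}
At most $m\nu$ terms of $U_l$ have $p$ in their support. By (A2) and \eqref{eq:nearly-affine}, their coefficients are at most $2a(p)$ in absolute value. Hence, for $0\le\mu\le N$,
\begin{equation}\label{eq:tail}
\sum_{l=\mu}^N\eta^{l+1}\big(|U_l|+|\nabla U_l|+|\nabla^2U_l|\big)\le\frac{A\eta^{\mu+1}}{4m}\,a\le\frac a4.
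\end{equation}

Taking $\mu=0$ gives \eqref{eq:close}. It also gives $\tilde a\ge\frac34a>0$ and
$$|\nabla^2\tilde F|\le\frac a\Lambda+\frac a4\le\tilde a,$$
which is (A3). Outside $\cN_\Lambda(E)$, we have $\nabla\tilde F=\nabla F$. On $\cN_\Lambda(E)$, we have $s\le\tau_0$, so $\tilde s\le\tau_0+A\eta\le1$ by Lemma~\ref{lem:perturb}. This proves (A2).

\smallskip
\emph{Step 3: Slopes near $E$.} Let $p\in S_0$, and let $\lambda<N$ be the index such that $p\in S_\lambda\setminus S_{\lambda+1}$. We claim that:
\begin{enumerate}
\item[(i)] $\tilde s(p)\le\max\{s(p),\tau_\lambda\}$;
\item[(ii)] if $s(p)\le\tau_\lambda$ and $S_\lambda$ does not obstruct $\fr$ at $p$, then $\tilde s(p)\le\tau_N$.
\end{enumerate}

Let
$$w=\nabla F(p),\qquad w'=w+\sum_{l\le\lambda}\eta^{l+1}\nabla U_l(p).$$
We apply Lemma~\ref{lem:decrease}. Let $\alpha$ range over the triples $(l,i,c)$ with $l\le\lambda$ and $c\in Z_{l,i}\cap B(p,R)$, and take
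$$i(\alpha)=i,\qquad g^\alpha=\eta^{l+1}\nabla h_{l,i,c}(p),\qquad b_\alpha=\partial_iF(c).$$
Since $p\in S_\lambda\subset S_l$, we have $g^\alpha\in P_i^*$. Also, $s(w)\le\tau_0$ and $\sum t_\alpha\le2\eta m\nu M\le1$. Because $s_i(c)\ge\kappa$, \eqref{eq:slope-cont} gives $\sigma_\alpha=s_i(p)\ge\kappa-4\epsilon\ge10\epsilon$, so the hypothesis on $b_\alpha$ follows from \eqref{eq:nearly-affine}. We conclude that $w'_0\ge\frac34a(p)$ and
\begin{equation}\label{eq:low-levels}
s(w')\le s(p)-\frac14\sum_\alpha t_\alpha\sigma_\alpha\le s(p).
\end{equation}

If $B(p,R)$ contains no center of level greater than $\lambda$, then $\nabla\tilde F(p)=w'$, and (i) holds. Otherwise, let $\mu>\lambda$ be the smallest level of such a center. By \eqref{eq:tail} and Lemma~\ref{lem:perturb},
$$\tilde s(p)\le s(w')+A\eta^{\mu+1}.$$
A center of level $\mu$ has slope at most $\tau_\mu$, so \eqref{eq:slope-cont} gives
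$$s(p)\le\tau_\mu+4m\epsilon\le\tau_\mu+A\eta^{\mu+1}.$$
Thus $\tilde s(p)\le\tau_\mu+2A\eta^{\mu+1}=\tau_{\mu-1}\le\tau_\lambda$. This proves (i). In both cases, we have also shown that
\begin{equation}\label{eq:high-levels}
\tilde s(p)\le s(w')+A\eta^{\lambda+2}.
\end{equation}

Now assume the hypotheses of (ii). If $s_i(p)<\kappa$ for every $i$, then $\tilde s(p)\le m\kappa+A\eta^2\le\tau_N$ by \eqref{eq:thresholds}. Otherwise, $p\in T_{\lambda,i}$ for some $i$, and there is a $c\in Z_{\lambda,i}$ with $d(p,c)<1$. For $\alpha=(\lambda,i,c)$, we have $t_\alpha=\eta^{\lambda+1}$ and $\sigma_\alpha\ge\kappa=20A\eta$. By \eqref{eq:low-levels}, \eqref{eq:high-levels}, and \eqref{eq:thresholds},
$$\tilde s(p)\le\tau_\lambda-5A\eta^{\lambda+2}+A\eta^{\lambda+2}\le\tau_N.$$
This proves (ii).

\smallskip
\emph{Step 4: Counting and separation.} We restore the index $j$. Let $p$ and $\lambda$ be as in Step 3; note that $\lambda$ does not depend on $j$. Suppose that $\tilde s^j(p)>\tau_l$. If $l\le\lambda$, then $s^j(p)>\tau_l$ by (i), and there are at most $k_0+\dots+k_{l-1}$ such $j$. If $l>\lambda$, then by (ii), either $s^j(p)>\tau_\lambda$ or $S_\lambda$ obstructs $\fr^j$ at $p$. Since $p\notin S_{\lambda+1}$, the number of such $j$ is at most
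$$(k_0+\dots+k_{\lambda-1})+k_\lambda\le k_0+\dots+k_{l-1}.$$
This proves (A4).

Finally, let $p,q\in E$ with $d(p,q)\ge3$. Since $k_0+\dots+k_{N-1}<K$, there is a $j$ with $s^j(p)\le\tau_N$. For this $j$, there is a center $c\in Z_N$ with $d(p,c)<1$, and then $\psi_c(p)=1$ and $\psi_c(q)=0$. Therefore
$$\tilde F^j(p)-\tilde F^j(q)=\epsilon\,\xi_c\,a^j(c)+X,$$
where $\xi_c$ is independent of the pair $(a^j(c),X)$. Multiplying by $\xi_c$ and taking expectations, we get
$$\E|\tilde F^j(p)-\tilde F^j(q)|\ge\epsilon\,\E a^j(c)=\epsilon.$$
This proves \eqref{eq:separate}.
\end{proof}

We can now embed $E$.

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
We may assume that $E$ has at least two points. Let $r_n=\Lambda^{-n}\operatorname{diam}E$. The nonrandom functions $F^j_0=\langle\pi,e^j_0\rangle$ have slope zero and are admissible at scale $r_0$. By Lemma~\ref{lem:step}, we obtain tuples $(F^j_n)$ that are admissible at scale $r_n$. We stop at an index $n_*$ such that $3r_{n_*}$ is less than every nonzero distance in $E$, and we let
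$$f(p)=\big(F^1_{n_*}(p),\dots,F^K_{n_*}(p)\big).$$
This takes values in the $\ell_1$--sum of $K$ finite-dimensional $L_1$ spaces, which is isometric to a subspace of $L_1$. By \eqref{eq:lipschitz}, $f$ is $2K$--Lipschitz.

Let $p,q\in E$ be distinct, and let $n$ be the least index with $3r_n\le d(p,q)$. Then $1\le n\le n_*$ and $d(p,q)<3\Lambda r_n$. By \eqref{eq:separate} and \eqref{eq:close},
$$\|f(p)-f(q)\|_1\ge\epsilon r_n-\frac12\sum_{n'>n}r_{n'}\ge\Big(\epsilon-\frac1\Lambda\Big)r_n\ge\frac\epsilon{6\Lambda}d(p,q).$$
Thus $E$ embeds with distortion $12K\Lambda/\epsilon$.
\end{proof}

\section{A two-dimensional set that does not embed}\label{sec:example}

In this section, we prove Theorem~\ref{thm:example}. The example is a union of horizontal surfaces that branch and rejoin along finer and finer grids. It is modeled on the branched squares that Lee and Sidiropoulos \cite{LS} used to prove $L_1$ distortion bounds for doubling spaces. Branching curves of a similar kind were placed in $\HH_1$ by Li \cite{Li} and in jet spaces by Gartland \cite{Ga}. The notation of this section is independent of the previous three, and the constants implicit in $\lesssim$ and $\approx$ are absolute.

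We identify $\HH_2$ with $\R^2\times\R^2\times\R$, with the product
$$(x,y,z)(x',y',z')=(x+x',y+y',z+z'+\langle y,x'\rangle).$$
Horizontal curves are those along which $\dot z=\langle y,\dot x\rangle$, and
\begin{equation}\label{eq:fiber}
d\big((x,y,z),(x,y',z')\big)\approx|y-y'|+|z-z'|^{1/2}.
\end{equation}
For a smooth $\varphi\from\R^2\to\R$, let $J\varphi(x)=(x,\nabla\varphi(x),\varphi(x))$; here $\nabla$ is the Euclidean gradient. The map $J\varphi$ takes unit-speed segments to horizontal curves of speed at most $1+|D^2\varphi|$, where $|\cdot|$ is the Hilbert--Schmidt norm.

Let $\Gamma=(\Z\times\R)\cup(\R\times\Z)$. Fix a smooth $\Z^2$--periodic function $\phi\ge0$ that vanishes exactly on $\Gamma$ and whose derivatives of orders $0$ through $3$ have norm at most $1$. Note that $\nabla\phi=0$ on $\Gamma$. Given $N\ge1$, let $\mu>0$ be the minimum of $\phi$ outside the open $\frac1{400N}$--neighborhood of $\Gamma$. Choose an integer $\Lambda\ge2^N$ with $\mu\Lambda^2\ge2+\sqrt N$, and let $\ell_k=\Lambda^{-k}$. For $\sigma=(\sigma_0,\dots,\sigma_{N-1})\in\{\pm1\}^N$ and $0\le n\le N$, define
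$$\varphi_{\sigma,n}(x)=\frac1{\sqrt N}\sum_{k<n}\sigma_k\ell_k^2\,\phi(x/\ell_k),\qquad J_\sigma=J\varphi_{\sigma,N}.$$
We write $\E$ for the average over $\sigma$, and $\sigma^k$ for the result of changing the sign of $\sigma_k$. By orthogonality,
\begin{equation}\label{eq:hessian}
\E|D^2\varphi_{\sigma,N}(x)|^2\le1.
\end{equation}

Call a pair $(x,\sigma)$ with $x\in[0,1]^2$ \emph{good} if $|D^2\varphi_{\sigma,n}(x)|\le10$ for all $n\le N$ and $\operatorname{dist}(x/\ell_k,\Gamma)\ge\frac1{400N}$ for all $k<N$. By \eqref{eq:hessian}, Doob's inequality, and a union bound, a uniformly random pair is good with probability at least $\frac{49}{50}$. Let
$$E_N=\{J_\sigma(x):(x,\sigma)\text{ is good}\}.$$
This is a compact set.

\begin{lemma}\label{lem:covering}
For $0<r\le R$, the intersection of $E_N$ with a ball of radius $R$ can be covered by $\lesssim(R/r)^2\min\{2^N,(R/r)^{1/N}\}$ balls of radius $r$.
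\end{lemma}

\begin{proof}
Suppose that $(x,\sigma)$ is good, $|x-x'|\le t$, and $\sigma_k=\sigma'_k$ whenever $\ell_k>t$. We claim that
\begin{equation}\label{eq:same-sheet}
d(J_\sigma(x),J_{\sigma'}(x'))\lesssim t.
\end{equation}
Indeed, let $\varphi$ be the common partial sum over the indices with $\ell_k>t$. Then $|D^2\varphi(x)|\le10$ and $|D^3\varphi|\le2/t$, so $d(J\varphi(x),J\varphi(x'))\lesssim t$. The sum of the remaining terms has size $\lesssim t^2$ and gradient $\lesssim t$, so \eqref{eq:same-sheet} follows from \eqref{eq:fiber}.

Now let $(x,\sigma)$ and $(x',\sigma')$ be good pairs whose images lie in the given ball. Then $|x-x'|\le2R$. Applying \eqref{eq:same-sheet} to the good pair $(x',\sigma')$ and the pair $(x,\sigma')$, we get $d(J_\sigma(x),J_{\sigma'}(x))\lesssim R$. On the other hand, if $k$ is the first index at which $\sigma$ and $\sigma'$ differ, then
$$|\varphi_{\sigma,N}(x)-\varphi_{\sigma',N}(x)|\ge\frac2{\sqrt N}\big(\mu\ell_k^2-2\ell_{k+1}^2\big)\ge\ell_{k+1}^2.$$
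By \eqref{eq:fiber}, there is thus an absolute constant $C$ such that the ball determines every sign $\sigma_k$ with $\ell_{k+1}>CR$. The number of choices for the remaining signs with $\ell_k>r$ is at most $2^N$, and it is also $\lesssim2^{\log_\Lambda(R/r)}\le(R/r)^{1/N}$. For each choice, \eqref{eq:same-sheet} and the doubling property let us cover the corresponding points by $\lesssim(R/r)^2$ balls of radius $r$.
\end{proof}

The obstruction to embedding $E_N$ is the following inequality.

\begin{lemma}\label{lem:poincare}
Let $F\from\HH_2\to\R$ be Lipschitz and let $F_\sigma=F\circ J_\sigma$. Then
$$\sum_{k<N}\frac1{\ell_k}\,\E\int_{[0,1]^2}|F_\sigma-F_{\sigma^k}|\lesssim\sqrt N\,\mathsf V,\qquad\text{where }\mathsf V=\E\int_{[0,1]^2}|\nabla F_\sigma|.$$
\end{lemma}

\begin{proof}
For $0\le k\le N$, let $\mathcal D_k$ be the subdivision of $[0,1]^2$ into squares of side $\ell_k$. If $I\in\mathcal D_k$, then the restriction of $J_\sigma$ to $\partial I$ depends only on $\sigma_0,\dots,\sigma_{k-1}$. By the divergence theorem, so does the vector
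$$v_\sigma(I)=\int_I\nabla F_\sigma.$$
Let $M_k=\E\sum_{I\in\mathcal D_k}|v_\sigma(I)|$. By the triangle inequality, $M_0\le\dots\le M_N\le\mathsf V$.

Fix $k<N$. For each $I\in\mathcal D_k$, choose an orthonormal basis $e,e'$ of $\R^2$, depending only on $I$ and $\sigma_0,\dots,\sigma_{k-1}$, such that $v_\sigma(I)=|v_\sigma(I)|e'$. Every $v\in\R^2$ satisfies $\langle v,e\rangle^2\le2|v|(|v|-\langle v,e'\rangle)$. Letting $I'$ range over the squares of $\mathcal D_{k+1}$ contained in $I$, we obtain from the Cauchy--Schwarz inequality that
\begin{equation}\label{eq:tilt}
\E\sum_{I\in\mathcal D_k}\sum_{I'}|\langle v_\sigma(I'),e\rangle|\le\sqrt{2\mathsf V(M_{k+1}-M_k)}.
\end{equation}

The function $u=(F_\sigma-F_{\sigma^k})\mathbf 1_I$ vanishes on $\partial I$, so it is Lipschitz on $\R^2$. Let $\chi$ be a standard mollifier at scale $\rho=\ell_k/\sqrt\Lambda$. Integrating $\partial_e(u*\chi)$ along lines parallel to $e$, we get
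$$\|u\|_1\le\|u-u*\chi\|_1+\|u*\chi\|_1\lesssim\rho\|\nabla u\|_1+\ell_k\|(\partial_eu)*\chi\|_1.$$
Translating $\chi$ by a distance $\lesssim\ell_{k+1}$ changes it by $\lesssim\ell_{k+1}/\rho=\Lambda^{-1/2}$ in $L_1$. Replacing each $\mathbf 1_{I'}\partial_eu$ by a point mass at the center of $I'$ therefore gives
$$\frac{\|u\|_1}{\ell_k}\lesssim\frac{\|\nabla u\|_1}{\sqrt\Lambda}+\sum_{I'}|\langle v_\sigma(I')-v_{\sigma^k}(I'),e\rangle|.$$
We sum over $I$, average over $\sigma$, and use \eqref{eq:tilt} to obtain
$$\frac1{\ell_k}\,\E\int_{[0,1]^2}|F_\sigma-F_{\sigma^k}|\lesssim\frac{\mathsf V}{\sqrt\Lambda}+\sqrt{\mathsf V(M_{k+1}-M_k)}.$$
Since $\Lambda\ge N$ and $\sum_k(M_{k+1}-M_k)\le\mathsf V$, the lemma follows by summing over $k$ and applying the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Suppose that $E_N$ embeds in $L_1$ with distortion $D$. Extend the embedding to $\HH_2$ by Theorem~\ref{thm:extension}, and compose it with the conditional expectation onto a fine dyadic partition of $[0,1]$. Since $E_N$ is compact, this produces a map $f$ from $\HH_2$ to a finite-dimensional $\ell_1$ space such that $\operatorname{Lip}(f)\lesssim1$ and
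$$\|f(p)-f(q)\|_1\ge D^{-1}d(p,q)-\ell_N\qquad\text{for all }p,q\in E_N.$$

Fix $k<N$. With probability at least $\frac15$, both $(x,\sigma)$ and $(x,\sigma^k)$ are good and $\operatorname{dist}(x/\ell_k,\Gamma)\ge\frac14$. In this case, $d(J_\sigma(x),J_{\sigma^k}(x))\gtrsim N^{-1/4}\ell_k$ by \eqref{eq:fiber}. Since $\sum_{k<N}\ell_N/\ell_k\le1$, it follows that
$$\frac{N^{3/4}}D\lesssim1+\sum_{k<N}\frac1{\ell_k}\,\E\int_{[0,1]^2}\|f\circ J_\sigma-f\circ J_{\sigma^k}\|_1.$$
We apply Lemma~\ref{lem:poincare} to each coordinate $F$ of $f$. Almost everywhere,
$$\sum_F|\nabla F_\sigma|\le\|\partial_{x_1}(f\circ J_\sigma)\|_1+\|\partial_{x_2}(f\circ J_\sigma)\|_1\lesssim1+|D^2\varphi_{\sigma,N}|.$$
By \eqref{eq:hessian}, we get $N^{3/4}/D\lesssim\sqrt N$. That is, $D\gtrsim N^{1/4}$.

For each $N$, let $E'_N$ be a translated and dilated copy of $E_N$ that lies in a ball of radius $4^{-N}/10$ centered at distance $4^{-N}$ from $\zero$. Then $E=\{\zero\}\cup\bigcup_NE'_N$ is compact and does not embed in $L_1$.

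Let $\beta>2$. By Lemma~\ref{lem:covering}, the sets $E'_N$ are $(C_\beta,\beta)$--homogeneous, with $C_\beta$ independent of $N$. Let $0<r\le R$. A ball of radius $R$ meets $\lesssim1+\log(R/r)$ of the sets $E'_N$ with $4^{-N}\ge r$, and all the other sets $E'_N$ lie in $B(\zero,2r)$. Hence $\dimA E\le\beta$. It follows that $\dimA E\le2$, and equality holds by Theorem~\ref{thm:two}.
\end{proof}

\end{document}
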